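\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\suc}{succ}
\DeclareMathOperator{\pred}{pred}
\DeclareMathOperator{\pot}{pot}
\DeclareMathOperator{\nxt}{next}
\DeclareMathOperator{\full}{full}
\DeclareMathOperator{\wake}{wake}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\FF}{\mathbb{F}}
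\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\UEOPL}{\mathsf{UEOPL}}
\newcommand{\arrival}{\textsc{Arrival}}
\newcommand{\uso}{\textsc{Unique-Sink-Orientation}}
\newcommand{\ueopl}{\textsc{UniqueEOPL}}

\title{Unique sink orientations are UEOPL-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The subexponential algorithms for \arrival{} guess a block of unknowns of a fixed-point equation, solve for the other unknowns, and then correct the guess.
The abstract setting for such recursions is a unique sink orientation (USO) of the cube: a map from $\{0,1\}^N$ to itself whose fixed-point equation keeps exactly one solution when any unknowns are replaced by guesses.
\arrival{}, simple stochastic games and the P-matrix linear complementarity problem all reduce to finding the fixed point, or sink, of a USO.
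Polynomial-time algorithms for the first two problems have recently been announced, and one may ask whether uniqueness alone makes a fixed point easy to find.

We prove that finding the sink of a USO is complete for the class $\UEOPL$, as conjectured by Fearnley et al.\ [JCSS 2020].

Our reduction turns any verifiable sequence of $2^L$ strings into a USO of dimension $\poly(L)$ whose sink encodes the last string.
A vertex of the cube is a $0/1$-matrix, and every string selects a few rows and columns on which the matrix is tested.
A greatest fixed point settles the conflicts between overlapping tests, and list decoding recovers from the matrix the strings that are needed to orient its edges.
\end{abstract}

\noindent\textbf{Keywords.} unique sink orientations, UEOPL, ARRIVAL, fixed points, list decoding

\section{Introduction}
\label{sec:introduction}

\arrival{} asks where a token ends up in a digraph whose vertices use their two out-arcs in turn~\cite{DGKMW}.
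For a decade, it was a standard example of a problem in $\mathsf{NP}\cap\mathsf{coNP}$ that resisted polynomial-time algorithms.
Its subexponential algorithms, by G\"artner, Haslebacher and Hoang~\cite{GHH}, by Haslebacher~\cite{Has}, and by Ghorbani, Lopes and Mnich~\cite{GLM}, follow one plan.
The numbers of visits to the vertices satisfy a fixed-point equation.
One guesses some of these numbers, solves for the others, and uses the outcome to correct the guess.
The last of these algorithms corrects a whole block of guesses with polynomially many recursive calls, and runs in time $2^{\Oh(n^{1/3}\log^{2/3}n)}$.
In recent preprints, Fan and Kim~\cite{FK} give a polynomial-time algorithm for \arrival{}, and Chen and Daskalakis~\cite{CD} give one for all $\ell_1$-contractions.
An algorithm of OpenAI, explained by Fearnley~\cite{Fea}, does the same for $\ell_\infty$-contractions, and hence for simple stochastic games.

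These algorithms exploit an order or a metric.
The plan of guessing and correcting needs much less, namely that every guess leaves an instance with a well-defined solution.
The standard model of this property is the following.
A map $F\colon\{0,1\}^N\to\{0,1\}^N$ is a \emph{unique sink orientation} (USO) if, for every set $J\subseteq\{1,\ldots,N\}$ and every guess for the entries outside $J$, exactly one vector $\x$ with these entries satisfies $F(\x)_j=x_j$ for all $j\in J$.
The name comes from the orientation of the cube in which the $j^{\text{th}}$ edge at a vertex $\x$ leaves $\x$ if $F(\x)_j\ne x_j$.
Every face of the cube then has exactly one sink, and the \emph{sink} of the whole cube is the fixed point of $F$.

USOs go back to the work of Stickney and Watson~\cite{SW78} on the P-matrix linear complementarity problem (P-LCP).
Szab\'o and Welzl~\cite{SzW} began their systematic study, and found the sink with $\Oh(1.61^N)$ evaluations of $F$.
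Besides P-LCP, sink finding covers linear programming~\cite{GS06}, simple stochastic games~\cite{GR} and, by an explicit reduction to P-LCP, also \arrival{}~\cite{HHS}.
A polynomial-time algorithm for it would solve all these problems for one common reason.

Fearnley, Gordon, Mehta and Savani~\cite{FGMS} introduced the class $\UEOPL$ (Unique End of Potential Line) for search problems with unique solutions, and they placed \arrival{}, P-LCP and sink finding in it.
They showed that One-Permutation Discrete Contraction is $\UEOPL$-complete.
This is a problem on exponentially large grids in which uniqueness is required only when the unknowns are guessed in one fixed order.
They conjectured that sink finding in USOs, where uniqueness is required for every set of guessed unknowns, is $\UEOPL$-hard as well.
The evidence for hardness so far comes from the query model.
Schurr and Szab\'o~\cite{SS} proved an almost quadratic lower bound for deterministic algorithms, and two very recent preprints give an almost cubic~\cite{Cubic} and a superpolynomial~\cite{Superpoly} lower bound, the latter for acyclic USOs.

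\subsection{Our contributions}

Our main contribution is a proof of this conjecture.
In the problem \uso{}, the map $F$ is given by a circuit, and we have to find its sink or a certificate that it is not a USO (Section~\ref{sec:preliminaries}).
The problem \ueopl{}, which defines the class $\UEOPL$, is recalled in Section~\ref{sec:line}.

\begin{theorem}
\label{thm:main}
\uso{} is $\UEOPL$-complete under deterministic polynomial-time many-one reductions.
The reduction maps every instance of \ueopl{} that has no violations to a USO.
\end{theorem}

So a polynomial-time algorithm for \uso{} exists if and only if every problem in $\UEOPL$ has one.
Completeness carries over to USOs of grids, which include cubes and lie in $\UEOPL$~\cite{BM}.

Theorem~\ref{thm:main} follows from our second contribution, which embeds an arbitrary sequence of exponential length into a USO.
Let $T\coloneqq2^L-1$, and let $\w=(w_0,\ldots,w_T)$ be a sequence of strings in $\{0,1\}^L$.
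An algorithm with \emph{line access} to $\w$ starts by knowing the pair $(0,w_0)$, and it can make two kinds of queries.
A \emph{check} of a pair $(t,w)$ tells whether $w=w_t$, and if so, the pair becomes known.
A \emph{step} from a known pair $(t,w_t)$ with $t<T$ makes $(t+1,w_{t+1})$ known.

\begin{theorem}
\label{thm:embed}
There is a deterministic algorithm $\A$ and, for every $L\ge1$, a dimension $N=\Oh(L^{96})$ with the following property.
For every sequence $\w$ as above, there is a USO $F_\w\colon\{0,1\}^N\to\{0,1\}^N$ such that $\A$, given $\x$ and line access to $\w$, computes $F_\w(\x)$ in time $\poly(L)$.
If $\x$ is the sink of $F_\w$, then the pair $(T,w_T)$ becomes known during this computation.
\end{theorem}

Theorem~\ref{thm:embed} applies directly to the \textsc{Sink-of-Verifiable-Line} instances that Bitansky, Paneth and Rosen~\cite{BPR} build from indistinguishability obfuscation.
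Under their assumptions, no polynomial-time algorithm finds the sink, even if the input is promised to be a USO.
There is also an unconditional consequence.
It shows that uniqueness alone does not allow one to correct a block of guesses with polynomially many evaluations, as is done for \arrival{} in~\cite{GLM}.

\begin{corollary}
\label{cor:query}
Every randomised algorithm that finds the sink of every $N$-dimensional USO with probability at least $1/2$ makes $2^{\Omega(N^{1/96})}$ evaluations in the worst case.
\end{corollary}

We have not tried to optimise the exponent.
We do not claim that our orientations are acyclic or that they come from a P-LCP, so the hardness of these two special cases is not settled here.

\subparagraph*{Paper outline.}
Section~\ref{sec:overview} describes the ideas of the construction, and Section~\ref{sec:preliminaries} states the known results that we use.
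Section~\ref{sec:line} turns \ueopl{} into a problem about verifiable lines.
Section~\ref{sec:samples} assigns a decodable sample to every string, and Section~\ref{sec:tests} builds tests from these samples.
Section~\ref{sec:orientation} defines $F_\w$ and proves that it is a USO.
Section~\ref{sec:evaluation} evaluates $F_\w$ with line access, which gives Theorem~\ref{thm:embed}.
Theorem~\ref{thm:main} and Corollary~\ref{cor:query} are derived in Section~\ref{sec:proof}.

\section{Overview}
\label{sec:overview}

Think of $F(\x)_j$ as the value that the vertex $\x$ \emph{wants} at entry $j$.
Two distinct vertices \emph{clash} if they agree at every entry at which they want the same value, and $F$ is a USO if and only if no two vertices clash (Proposition~\ref{prop:sw}).
So wanting a value is a way of \emph{reading} an entry: two clashing vertices that read an entry in the same way see the same bit.
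To prove that $F$ is a USO, we show that two clashing vertices take the same decisions throughout the definition of $F$.
They then want the same values everywhere, so they are equal, which is a contradiction.

This argument is immediate if $F$ is a decision tree, which chooses the next entry and the value wanted there from the bits read so far.
But the sink of a decision tree is found with $N$ evaluations.
To follow an exponentially long sequence, the same entries must serve different strings at different times, and old strings must be forgotten.

\subparagraph*{Checkpoints.}
Every vertex determines a time $t\in\{0,\ldots,T\}$ by a binary search with $L$ levels.
At each level, it tests the string in the middle of the current interval, which we call the \emph{key} of the level.
If the test succeeds, the search continues in the second half of the interval, and the first half plays no further role.
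So the orientation at a vertex involves only $L$ strings.
Such checkpoints are familiar from Bennett's pebbling strategy~\cite{Ben} and from its use for verifiable lines~\cite{BPR,FGMS}.
The new difficulty is that the outcomes of the tests must be the same at any two clashing vertices, although a vertex usually cannot compute the keys of its failed tests, which lie far in its future.

\subparagraph*{Rows and columns.}
A vertex is a square $0/1$-matrix.
A row is read by wanting zeros in it, and a column by wanting ones.
The \emph{error} of a row is its fraction of ones, and the error of a column is its fraction of zeros.
We group the rows into \emph{bands}, and likewise the columns.
Every entry counts as an error for its row or for its column, so every matrix has a band with average error at least $1/2$.

A key selects a small sample of every band.
Its test reads these samples, and it inspects a few bands in full: some that the key selects, and those whose samples stand out as the worst.
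The test passes if no inspected band has error above a threshold.
Both outcomes are informative.
A failed test exhibits a band with a large error, which is a defect that no longer refers to the key.
If a test passes although such a band exists, then the choices of the key are unrepresentative of the matrix, and the key can be recovered from the matrix by list decoding (Lemma~\ref{lem:decode}).
In particular, a vertex knows every key that passes for both the rows and the columns.

\subparagraph*{Unknown keys.}
A vertex with time $t<T$ knows $w_t$, and hence also $w_{t+1}$, which is the key of its last failed level.
The test of this key exhibits a bad band, say of rows.
The vertex then wants zeros at all entries that no test needs, so that it reads almost all of every row.
The thresholds increase with the level, so the bad band is well above the thresholds of all earlier levels.
Thus the vertex can decode every key of an earlier level that passes, or nearly passes, for the rows, and it runs the tests of these keys as well.
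The remaining keys of earlier levels are far from passing, also at any clashing vertex, and they need not be known.

\subparagraph*{Overlapping tests.}
The rows that are read cross the columns that are read, and a crossing entry can be read in only one way.
There are few such entries, but a single one can change the outcome of a test.
We therefore replace the error of a row by the interval of its possible values when the contested entries are hidden, and we give every test the benefit of the doubt.
Hiding more entries then makes more tests pass and makes them claim more rows and columns.
This defines a monotone operator, and we take its greatest fixed point among the small sets of rows and columns, which we call its \emph{core}.
A contested entry goes to whichever of its row and column survives longer in the iteration that shrinks towards the cores.
The maximality of the cores forces two clashing vertices to have the same cores (Lemma~\ref{lem:same-core}).
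This is the central step of the proof.

\section{Preliminaries}
\label{sec:preliminaries}

\subparagraph*{Notation.}
We write $[q]\coloneqq\{1,\ldots,q\}$, while $[a,b]$ denotes a closed interval of real numbers.
For $\y\in\mathbb{R}^q$ and a non-empty set $X\subseteq[q]$, we write $\avg_X\y$ for the average of the entries $y_a$ with $a\in X$.
All expectations are over uniform distributions.

\subparagraph*{Unique sink orientations.}
Let $F\colon\{0,1\}^N\to\{0,1\}^N$.
Two vertices $\x\ne\x'$ \emph{clash} if $x_j=x'_j$ for every $j$ with $F(\x)_j=F(\x')_j$.
USOs are usually described by the \emph{outmap} $s(\x)\coloneqq\x\oplus F(\x)$, and then a clash is a pair of distinct vertices with $(\x\oplus\x')\wedge(s(\x)\oplus s(\x'))=\mathbf{0}$.

\begin{proposition}[\cite{SzW}]
\label{prop:sw}
A map $F\colon\{0,1\}^N\to\{0,1\}^N$ is a USO if and only if no two vertices clash.
\end{proposition}

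In the problem \uso{}, we are given a circuit for $F$, and we have to find a fixed point of $F$ or two vertices that clash.
The original definition~\cite{FGMS} also lets the circuit declare the outmap at a vertex to be undefined, and accepts such a vertex as a solution.
Our reduction does not use this option, so Theorem~\ref{thm:main} holds for both versions.

\begin{proposition}[\cite{FGMS}]
\label{prop:member}
\uso{} lies in $\UEOPL$.
\end{proposition}

\subparagraph*{List decoding.}
We use the list decoding algorithm for Reed--Solomon codes of Guruswami and Sudan.
Its root-finding step is deterministic if time polynomial in the size of the field is allowed~\cite{RR}.

\begin{proposition}[\cite{GS99,RR}]
\label{prop:gs}
Let $\FF$ be a finite field, let $Z\subseteq\FF^2$, and let $D$ and $A$ be positive integers with $A>\sqrt{D\cdot|Z|}$.
All polynomials over $\FF$ of degree at most $D$ whose graphs contain at least $A$ points of $Z$ can be listed deterministically in time $\poly(|\FF|,D)$.
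\end{proposition}

\section{The \ueopl{} problem}
\label{sec:line}

\begin{definition}[\ueopl{}~\cite{FGMS}]
\label{def:ueopl}
An instance consists of circuits $\suc,\pred\colon\{0,1\}^n\to\{0,1\}^n$ and $\pot\colon\{0,1\}^n\to\{0,\ldots,2^{n'}-1\}$ with $\pred(0^n)=0^n\ne\suc(0^n)$ and $\pot(0^n)=0$.
A solution is one of the following:
\begin{itemize}
\item[(E)] a string $v$ with $\pred(\suc(v))\ne v$;
\item[(V1)] a string $v$ with $\suc(v)\ne v$, $\pred(\suc(v))=v$ and $\pot(\suc(v))\le\pot(v)$;
\item[(V2)] a string $v\ne0^n$ with $\suc(\pred(v))\ne v$;
\item[(V3)] strings $v\ne v'$ with $\suc(v)\ne v$ and $\suc(v')\ne v'$ such that $\pot(v)=\pot(v')$ or $\pot(v)<\pot(v')<\pot(\suc(v))$.
\end{itemize}
Solutions of the last three kinds are \emph{violations}.
The class $\UEOPL$ consists of the total search problems that reduce to \ueopl{} in polynomial time.
\end{definition}

It is convenient to use the potential as a clock.
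This is a standard step, and similar normal forms appear in~\cite{FGMS}.

\begin{definition}[Verifiable lines]
\label{def:line}
Let $L\ge1$ and $T\coloneqq2^L-1$.
A \emph{verifiable line} consists of a string $w_0\in\{0,1\}^L$, a circuit that declares some pairs $(t,w)\in\{0,\ldots,T\}\times\{0,1\}^L$ to be \emph{valid}, and a circuit $\nxt$.
We require that $(0,w_0)$ is valid, and that $(t+1,\nxt(t,w))$ is valid whenever $(t,w)$ is valid and $t<T$.
A \emph{solution} is a valid pair $(T,w)$, or two valid pairs $(t,w)$ and $(t,w')$ with $w\ne w'$.
\end{definition}

\begin{lemma}
\label{lem:line}
Given an instance of \ueopl{} and $L\ge\max\{n,n'\}$, one can compute, in time polynomial in $L$ and the size of the instance, a verifiable line from each of whose solutions a solution of the instance can be computed in polynomial time.
If the instance has no violations, then every time $t$ has exactly one valid pair.
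\end{lemma}
\begin{proof}
We pad strings of length $n$ with zeros to length $L$, and all other strings are never valid.
Call $v$ a \emph{node} if $\suc(v)\ne v$.
Call a node $v$ \emph{final} if $\pred(\suc(v))\ne v$, or $\pot(\suc(v))\le\pot(v)$, or $\suc(v)$ is not a node.
Every final node $v$ gives a solution.
Indeed, if $v$ is not of kind (E) or (V1), then $u\coloneqq\suc(v)$ satisfies $\suc(u)=u$ and $\pred(u)=v\ne u$, so $u$ is of kind (E).

Let $(t,v)$ be valid if $v$ is a node with $\pot(v)\le t$ that is final or satisfies $t<\pot(\suc(v))$.
Then $(0,0^n)$ is valid, and we let $w_0\coloneqq0^n$.
Let $\nxt(t,v)$ be $v$ if $(t+1,v)$ is valid, and $\suc(v)$ otherwise.
If $(t,v)$ is valid and $(t+1,v)$ is not, then $v$ is not final and $\pot(\suc(v))=t+1$.
So $\suc(v)$ is a node with potential $t+1$, and $(t+1,\suc(v))$ is valid.
Hence we have defined a verifiable line.

If $(T,v)$ is valid, then $v$ is final, as no potential exceeds $T$.
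Now let $(t,v)$ and $(t,v')$ be valid, with $v\ne v'$ and $\pot(v)\le\pot(v')$.
Then $v$ is final, or $\pot(v)\le\pot(v')\le t<\pot(\suc(v))$, which is a solution of kind (V3).

Finally, suppose that there are no violations.
Let $v\ne0^n$ be a node, and let $u\coloneqq\pred(v)$.
As there is no (V2), we have $\suc(u)=v$, so $u\ne v$ and $u$ is a node.
As there is no (V1), we have $\pot(u)<\pot(v)$, so $u$ is not final.
Repeating this argument leads to $0^n$, since the potential decreases.
So the nodes form a single path from $0^n$ with strictly increasing potentials, on which only the last node can be final.
Different nodes are therefore valid at different times.
Every time has at least one valid pair by Definition~\ref{def:line}.
\end{proof}

\section{Decodable samples}
\label{sec:samples}

Every string has to select a small set that represents any given vector well, apart from a few exceptional strings that we can find.
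The link between such samplers and list decoding is well known, see Ta-Shma and Zuckerman~\cite{TZ}.
We use the usual concatenation of a Reed--Solomon code with a Hadamard-type code, cf.~\cite{STV}, and we include the proof of the form that we need.

\begin{lemma}
\label{lem:sampler}
Let $L\ge1$, and let $Q\ge2$ be a power of two.
There are a multiple $q=\Oh(L^2Q^{11})$ of $Q$ and, for every $w\in\{0,1\}^L$, a set $S(w)\subseteq[q]$ of size $q/Q$, each computable in time $\poly(L,Q)$, with the following property.
Call $w$ \emph{biased} for a vector $\y\in[0,1]^q$ if
\[
	\bigl|\avg_{S(w)}\y-\avg_{[q]}\y\bigr|\ge1/Q\enspace.
\]
Given a rational vector $\y$, all strings that are biased for it can be listed deterministically in time polynomial in $L$, $Q$ and the encoding length of $\y$.
\end{lemma}
\begin{proof}
Let $\FF$ be the smallest field of characteristic two with $|\FF|\ge64LQ^5$.
Let $G$ be the vector space over $\FF_2$ with $Q$ elements, and fix a surjective $\FF_2$-linear map $\pi\colon\FF\to G$.
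Let $q\coloneqq|\FF|^2\cdot Q$, and identify $[q]$ with $\FF\times\FF\times G$.
Let $p_w$ be the polynomial of degree less than $L$ whose coefficients are the bits of $w$, and let
\[
	S(w)\coloneqq\bigl\{\bigl(\alpha,\gamma,\pi(\gamma\cdot p_w(\alpha))\bigr):\alpha,\gamma\in\FF\bigr\}\enspace.
\]
For $\alpha,z\in\FF$, let
\[
	d(\alpha,z)\coloneqq\EE_{\gamma}\,y_{(\alpha,\gamma,\pi(\gamma z))}-\EE_{\gamma,\xi}\,y_{(\alpha,\gamma,\xi)}\enspace,
\]
where $\gamma\in\FF$ and $\xi\in G$.
Then $|d(\alpha,z)|\le1$ and $\avg_{S(w)}\y-\avg_{[q]}\y=\EE_\alpha\,d(\alpha,p_w(\alpha))$.

We first show that $d(\alpha,z)$ is small for most $z$.
Fix $\alpha$, and expand $y_{(\alpha,\gamma,\xi)}=\sum_\chi c_\chi(\gamma)\chi(\xi)$ in the characters $\chi\colon G\to\{-1,1\}$.
By Parseval's identity, $\sum_\chi c_\chi(\gamma)^2\le1$ for every $\gamma$.
We have $d(\alpha,z)=\sum_{\chi\ne1}\EE_\gamma\,c_\chi(\gamma)\chi(\pi(\gamma z))$.
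For a fixed $\chi\ne1$, the functions $\gamma\mapsto\chi(\pi(\gamma z))$ with $z\in\FF$ are orthonormal, because $\pi(\gamma(z+z'))$ is uniform on $G$ when $z\ne z'$.
So the Cauchy--Schwarz inequality and Bessel's inequality give
\[
	\sum_{z\in\FF}d(\alpha,z)^2\le Q\sum_{\chi\ne1}\sum_{z\in\FF}\bigl(\EE_\gamma\,c_\chi(\gamma)\chi(\pi(\gamma z))\bigr)^2\le Q\sum_{\chi\ne1}\EE_\gamma\,c_\chi(\gamma)^2\le Q\enspace.
\]
Hence the set $Z\coloneqq\{(\alpha,z):|d(\alpha,z)|\ge1/(2Q)\}$ has at most $4Q^3|\FF|$ elements, and it can be computed from $\y$.

If $w$ is biased, then $(\alpha,p_w(\alpha))\in Z$ for at least $A\coloneqq|\FF|/(2Q)$ values of $\alpha$, since the other values contribute at most $1/(2Q)$ to $|\EE_\alpha\,d(\alpha,p_w(\alpha))|$.
We have $A^2\ge16LQ^3|\FF|>L\cdot|Z|$.
So the list of Proposition~\ref{prop:gs} with $D=L$ contains $p_w$ for every biased $w$, and we test each of its members directly.
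\end{proof}

\section{Testing rows and columns}
\label{sec:tests}

From now on, we fix $L\ge1$ and let
\[
	\eta\coloneqq\frac1{22(L+1)}\qquad\text{and}\qquad\theta_h\coloneqq11h\eta\quad\text{for }h=0,\ldots,L\enspace.
\]
Let $Q$ be the smallest power of two with $Q\ge12L/\eta$, and let $q$ and $S(w)$ be as in Lemma~\ref{lem:sampler}.
Let $K\coloneqq q/Q$, $m\coloneqq q^2$ and $N\coloneqq m^2$.
Then $Q=\Oh(L^2)$, $q=\Oh(L^{24})$ and $N=\Oh(L^{96})$.

We regard a vertex $\x\in\{0,1\}^N$ as an $m\times m$ matrix.
A \emph{lane} is a row or a column.
Rows have \emph{type}~$0$ and columns have type~$1$.
We index the lanes of each type by the pairs $(i,a)\in[q]^2$, and the $q$ lanes of one type with the same first index $i$ form the \emph{band} $i$ of this type.
The \emph{error} $e_\ell(\x)$ of a lane $\ell$ is the fraction of its entries that differ from its type, and the error of a band is the average error of its lanes.

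\subsection{Estimates}

Let $\Lambda$ be a set of lanes.
We call $\Lambda$ \emph{small} if $|\Lambda|\le\eta m$.
An entry of a lane $\ell$ is \emph{hidden} by $\Lambda$ if the other lane through this entry belongs to $\Lambda$.
If $\ell$ has $c$ hidden entries, and $a$ of its remaining entries differ from its type, then we let
\[
	I_\ell(\x,\Lambda)\coloneqq\Bigl[\frac am,\frac{a+c}m\Bigr]\enspace.
\]
The endpoints are the least and the greatest error that $\ell$ can get by changing its hidden entries.
Therefore,
\begin{align}
	e_\ell(\x)\in I_\ell(\x,\Lambda)&\subseteq I_\ell(\x,\Gamma)&&\text{if }\Lambda\subseteq\Gamma,\label{eq:nested}\\
	I_\ell(\x,\Lambda)&\subseteq[e_\ell(\x)-\eta,\,e_\ell(\x)+\eta]&&\text{if $\Lambda$ is small}.\label{eq:accurate}
\end{align}

An \emph{estimate} of type $b$ is a family $E=(E_\ell)$ of non-empty bounded closed intervals, one for every lane of type $b$.
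We write $I^b(\x,\Lambda)$ for the estimate formed by the intervals $I_\ell(\x,\Lambda)$.
The \emph{widened} estimate $\tilde I^b(\x,\Lambda)$ is obtained from it by extending every interval by $\eta$ at both ends.
By~\eqref{eq:nested} and~\eqref{eq:accurate}, its intervals satisfy
\begin{equation}
\label{eq:widened}
	I_\ell(\x,\Gamma)\subseteq\tilde I_\ell(\x,\Lambda)\subseteq[e_\ell(\x)-2\eta,\,e_\ell(\x)+2\eta]\qquad\text{for all small }\Gamma\text{ and }\Lambda\enspace.
\end{equation}

\subsection{Tests}

\begin{definition}[Tests]
\label{def:test}
Let $w\in\{0,1\}^L$, and let $E$ be an estimate of type $b$.
The \emph{sample lanes} of $w$ of type $b$ are the lanes $(i,a)$ of this type with $i\in[q]$ and $a\in S(w)$.
Let $\sigma_i^-$ and $\sigma_i^+$ be the averages of the lower and of the upper endpoints of $E$ over the sample lanes in band $i$.
Let $\beta_i^-$ be the average of the lower endpoints over all lanes in band $i$.
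\begin{itemize}
\item Band $i$ is \emph{reserved} if $i\in S(w)$, or if at most $K$ bands $j$ satisfy $\sigma_j^-\ge\sigma_i^+-2\eta$.
\item Band $i$ is \emph{inspected} if $i\in S(w)$, or if at most $K$ bands $j$ satisfy $\sigma_j^+\ge\sigma_i^--2\eta$.
\end{itemize}
The set $C(w,E)$ consists of the sample lanes of type $b$ and of all lanes in reserved bands.
We say that $w$ \emph{passes} $E$ \emph{at threshold} $\theta$ if $\beta_i^-\le\theta$ for every inspected band $i$.
\end{definition}

In words, apart from the bands in $S(w)$, a band is reserved if its sample may stand out, and inspected if its sample certainly stands out.
Every inspected band is reserved, since $\sigma_j^-\le\sigma_j^+$ for all $j$.
We need three properties of tests.
The first says that wider intervals only help, and that only the lanes in $C(w,E)$ matter.

\begin{lemma}
\label{lem:local}
Let $E$ and $E'$ be estimates of the same type.
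\begin{enumerate}
\item[(a)] If $E_\ell\subseteq E'_\ell$ for all sample lanes $\ell$ of $w$, then $C(w,E)\subseteq C(w,E')$.
\item[(b)] If $E_\ell\subseteq E'_\ell$ for all $\ell\in C(w,E)$, and $w$ passes $E$ at threshold $\theta$, then $w$ passes $E'$ at threshold $\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both parts, no $\sigma_j^-$ increases and no $\sigma_j^+$ decreases when $E$ is replaced by $E'$.
So every band that is reserved for $E$ is reserved for $E'$, which is (a).
Likewise, every band $i$ that is inspected for $E'$ is inspected for $E$.
Its lanes then lie in $C(w,E)$, so in (b) the value $\beta_i^-$ does not increase, and it remains at most $\theta$.
\end{proof}

The second property is that a test uses few lanes, whichever entries are hidden.

\begin{lemma}
\label{lem:envelope}
Given $\x$ and $w$, one can compute in time $\poly(L)$ a set $\Omega(\x,w)$ of at most $6m/Q$ lanes that contains $C(w,I^b(\x,\Lambda))$ for both types $b$ and all small sets $\Lambda$.
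\end{lemma}
\begin{proof}
Fix a type, and let $\sigma_i$ be the average error of the sample lanes in band $i$.
Let $X$ be the set of bands $i$ for which at most $K$ bands $j$ satisfy $\sigma_j\ge\sigma_i$.
Applying this condition to a member of $X$ with the smallest $\sigma_i$ shows that $|X|\le K$.
If $\Lambda$ is small, then by~\eqref{eq:accurate}, $\sigma_j\ge\sigma_i$ implies $\sigma_j^-\ge\sigma_i^+-2\eta$.
So every reserved band lies in $S(w)\cup X$.
The sample lanes and the lanes of these bands are at most $qK+2Kq=3m/Q$ lanes.
We take their union over both types.
\end{proof}

The third property is that a string that overlooks a bad band can be decoded.

\begin{lemma}
\label{lem:decode}
Given $\x$, one can compute in time $\poly(L)$ a list $\mathcal{L}(\x)\subseteq\{0,1\}^L$ with the following property.
Let $\Lambda$ be small, and suppose that $w$ passes $I^b(\x,\Lambda)$ or $\tilde I^b(\x,\Lambda)$ at threshold $\theta$.
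If some band of type $b$ has error greater than $\theta+10\eta$, then $w\in\mathcal{L}(\x)$.
\end{lemma}
\begin{proof}
For each of the two types, we apply Lemma~\ref{lem:sampler} to $q+1$ vectors.
For every band, we take the vector of the errors of its $q$ lanes.
We also take the indicator vector of a set $J$ of $K$ bands with the largest errors, where ties are broken by the index.
The list $\mathcal{L}(\x)$ consists of all strings that are biased for one of these vectors.

Suppose that $w\notin\mathcal{L}(\x)$ passes as in the statement.
We use the notation of Definition~\ref{def:test} for the estimate that $w$ passes.
By~\eqref{eq:widened}, its endpoints are within $2\eta$ of the errors.
Let $\beta_j$ be the error of band $j$ of type $b$, and let $\sigma_j$ be the average error of its sample lanes.
As $w$ is not biased, we have $|\sigma_j-\beta_j|<1/Q\le\eta$ for all $j$.
Moreover, $S(w)$ meets $J$, because the indicator vector of $J$ has average $1/Q$.
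A band in $S(w)\cap J$ is inspected, so its error is at most $\theta+2\eta$.
By the choice of $J$, every $j\notin J$ therefore satisfies $\beta_j\le\theta+2\eta$, and hence
\[
	\sigma_j^+\le\sigma_j+2\eta\le\beta_j+3\eta\le\theta+5\eta\enspace.
\]
Now let $i$ be a band with $\beta_i>\theta+10\eta$.
Then $\sigma_i^--2\eta\ge\beta_i-5\eta>\theta+5\eta$.
So only the $K$ bands $j\in J$ can satisfy $\sigma_j^+\ge\sigma_i^--2\eta$, which means that $i$ is inspected.
But $\beta_i^-\ge\beta_i-2\eta>\theta$, a contradiction.
\end{proof}

\section{The orientation}
\label{sec:orientation}

In this section, we fix a sequence $\w=(w_0,\ldots,w_T)$ and define $F\coloneqq F_\w$.
The definition uses the whole sequence freely, and we turn to line access only in Section~\ref{sec:evaluation}.

\subsection{Rules and cores}

A \emph{rule} may \emph{fire} at a pair $(\x,\Lambda)$, and if it does, it \emph{claims} a set of lanes.

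\begin{definition}[Rules]
\label{def:rules}
Let $w\in\{0,1\}^L$, and let $\theta$ be a threshold.
\begin{itemize}
\item For $B\subseteq\{0,1\}$, the \emph{full rule} $\full(w,\theta,B)$ fires at $(\x,\Lambda)$ if $w$ passes $I^b(\x,\Lambda)$ at threshold $\theta$ for every $b\in B$.
It claims $C(w,I^0(\x,\Lambda))\cup C(w,I^1(\x,\Lambda))$.
\item For $b\in\{0,1\}$, the \emph{wake-up rule} $\wake(w,\theta,b)$ fires at $(\x,\Lambda)$ if $w$ passes the widened estimate $\tilde I^b(\x,\Lambda)$ at threshold $\theta$.
It claims the sample lanes of $w$ of type $1-b$.
\end{itemize}
\end{definition}

Note that $\full(w,\theta,\varnothing)$ always fires, and that a full rule that fires claims the sample lanes of both types.
Applying Lemma~\ref{lem:local} to both types gives the following.

\begin{lemma}
\label{lem:transfer}
Suppose that a full rule fires at $(\x,\Lambda)$ and claims the set $C$.
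If $I_\ell(\x,\Lambda)\subseteq I_\ell(\x',\Gamma)$ for all $\ell\in C$, then the rule fires at $(\x',\Gamma)$ and claims a superset of $C$.\qed
\end{lemma}

\begin{lemma}
\label{lem:core}
Let $\x$ be a vertex, and let $\R$ be a set of rules that use at most $L$ different strings.
Let $\Phi(\Lambda)$ be the set of lanes claimed by the rules of $\R$ that fire at $(\x,\Lambda)$.
\begin{enumerate}
\item[(a)] If $\Lambda\subseteq\Gamma$, then every rule that fires at $(\x,\Lambda)$ fires at $(\x,\Gamma)$, and $\Phi(\Lambda)\subseteq\Phi(\Gamma)$.
\item[(b)] There is a unique set $\Lambda^*$ with $\Phi(\Lambda^*)=\Lambda^*$ and $|\Lambda^*|\le\eta m/2$ that contains every small set $\Gamma$ with $\Gamma\subseteq\Phi(\Gamma)$.
\item[(c)] If $\Gamma_0\supseteq\Lambda^*$ is small and $\Phi(\Gamma_0)\subseteq\Gamma_0$, then the sequence $\Gamma_0,\Phi(\Gamma_0),\Phi(\Phi(\Gamma_0)),\ldots$ decreases until it reaches $\Lambda^*$.
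\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from~\eqref{eq:nested} and Lemma~\ref{lem:local}.
The rest is the usual construction of a greatest fixed point~\cite{Tar}.
If $\Phi(\Gamma_0)\subseteq\Gamma_0$, then by (a), the sequence in (c) decreases until it reaches a fixed point.
By induction, every member of the sequence contains every $\Gamma\subseteq\Gamma_0$ with $\Gamma\subseteq\Phi(\Gamma)$.

Let $\Omega$ be the union of the sets $\Omega(\x,w)$ of Lemma~\ref{lem:envelope} over the strings $w$ used in $\R$.
Then $|\Omega|\le6Lm/Q\le\eta m/2$, and $\Phi$ maps every small set to a subset of $\Omega$.
In particular, $\Phi(\Omega)\subseteq\Omega$, and every small $\Gamma$ with $\Gamma\subseteq\Phi(\Gamma)$ is a subset of $\Omega$.
So the fixed point reached from $\Gamma_0=\Omega$ has the properties in (b), and any two sets with these properties contain each other.
In (c), the fixed point that is reached contains $\Lambda^*$ and is small, so it equals $\Lambda^*$ by (b).
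\end{proof}

We call $\Lambda^*$ the \emph{core} of $\R$ at $\x$.

\subsection{The map}

Algorithm~\ref{algo:map} defines $F(\x)$.
It builds sets of rules $\R_1\subseteq\cdots\subseteq\R_{L+2}$, which use only the \emph{keys} $u_1,\ldots,u_L$.
For every \emph{stage} $s\in[L+2]$, we write $\Phi_s$ for the operator of Lemma~\ref{lem:core} for $\R_s$ and $\x$, and $\Lambda_s$ for the core of $\R_s$ at $\x$.
After the first loop, $t$ is the time of the vertex, and $f$ is the last level that failed, or $0$ if no level failed.
A band is \emph{heavy} if all its lanes lie in $\Lambda_{L+1}$ and the lower endpoints of their intervals $I_\ell(\x,\Lambda_{L+1})$ have average greater than $\theta_f-\eta$.

\begin{algorithm}[ht]
\caption{The definition of $F(\x)$.}
\label{algo:map}
\begin{algorithmic}[1]
\Require A vertex $\x\in\{0,1\}^N$. The sequence $\w$ is fixed.
\Ensure The vertex $F(\x)$.
\State $t\gets0$, \ $f\gets0$, \ $\R_0\gets\varnothing$
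\For{$h=1,\ldots,L$}
	\State $u_h\gets w_{t+2^{L-h}}$ \label{line:key}
	\State $\R_h\gets\R_{h-1}\cup\{\full(u_h,\theta_h,\{0,1\})\}$
	\If{$\full(u_h,\theta_h,\{0,1\})$ fires at $(\x,\Lambda_h)$}
		\State $t\gets t+2^{L-h}$ \Comment{Level $h$ \emph{succeeds}}
	\Else
		\State $f\gets h$ \Comment{Level $h$ \emph{fails}}
	\EndIf
\EndFor
\State $\R_{L+1}\gets\R_L\cup\{\full(u_f,\theta_f,\varnothing)\}$ if $f\ge1$, and $\R_{L+1}\gets\R_L$ otherwise \label{line:next}
\State $b\gets0$ if some band of type $0$ is heavy, and $b\gets1$ otherwise \Comment{The \emph{mode}}
\State $\R_{L+2}\gets\R_{L+1}\cup\{\full(u_g,\theta_g,\{b\}),\ \wake(u_g,\theta_g,b):1\le g<f\}$ \label{line:top}
\State $\Gamma\gets\Lambda_{L+2}$, and start the \emph{chain} with $\Gamma$
\For{$s=L+1,\ldots,1$}
	\While{$\Phi_s(\Gamma)\ne\Gamma$}
		\State $\Gamma\gets\Phi_s(\Gamma)$, and append $\Gamma$ to the chain
	\EndWhile
\EndFor
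\State Let the \emph{rank} of a lane be the number of members of the chain that contain it
\State \Return the matrix whose entry in row $r$ and column $c$ is $0$ if $r$ has greater rank than $c$, is $1$ if $c$ has greater rank than $r$, and is $b$ if the ranks are equal
\end{algorithmic}
\end{algorithm}

We check that the second loop ends.
Since $\R_s\subseteq\R_{s+1}$, we have $\Lambda_s=\Phi_s(\Lambda_s)\subseteq\Phi_{s+1}(\Lambda_s)$, and so $\Lambda_s\subseteq\Lambda_{s+1}$ by Lemma~\ref{lem:core}(b).
Also $\Phi_s(\Lambda_{s+1})\subseteq\Phi_{s+1}(\Lambda_{s+1})=\Lambda_{s+1}$.
By Lemma~\ref{lem:core}(c), round $s$ of the second loop decreases $\Gamma$ from $\Lambda_{s+1}$ to $\Lambda_s$.
Hence the chain is a decreasing sequence of small sets, and it includes all the cores
\[
	\Lambda_{L+2}\supseteq\Lambda_{L+1}\supseteq\cdots\supseteq\Lambda_1\enspace.
\]

\begin{lemma}
\label{lem:heavy}
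If $f\ge1$, then $u_f=w_{t+1}$ for the final value of $t$, and some band of type $b$ is heavy.
\end{lemma}
\begin{proof}
Let $t_0$ be the value of $t$ at level $f$.
All later levels succeed, so the final value is $t_0+\sum_{h>f}2^{L-h}=t_0+2^{L-f}-1$.
This gives the first claim.

Since level $f$ fails, $u_f$ does not pass $I^c(\x,\Lambda_f)$ at threshold $\theta_f$, for some type $c$.
So some inspected band $i$ of type $c$ has $\beta_i^->\theta_f$, and its error is greater than $\theta_f$ by~\eqref{eq:nested}.
The band is reserved, so $\full(u_f,\theta_f,\varnothing)$ claims its lanes at $(\x,\Lambda_f)$.
Hence they lie in $\Phi_{L+1}(\Lambda_f)\subseteq\Phi_{L+1}(\Lambda_{L+1})=\Lambda_{L+1}$.
By~\eqref{eq:accurate}, the band is heavy.
So a heavy band exists, and by the choice of the mode, there is one of type $b$.
\end{proof}

\subsection{Ruling out clashes}

We say that $\x$ \emph{reads} a lane $\ell$ \emph{outside} a set $\Gamma$ of lanes if $F(\x)$ equals the type of $\ell$ at every entry of $\ell$ that is not hidden by $\Gamma$.

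\begin{lemma}
\label{lem:read}
Let $\ell$ be a lane, and let $\Gamma$ be a set of lanes.
\begin{enumerate}
\item[(a)] If $\ell\in\Gamma_0\subseteq\Gamma$ for a member $\Gamma_0$ of the chain of $\x$, then $\x$ reads $\ell$ outside $\Gamma$.
\item[(b)] If the type of $\ell$ is the mode of $\x$, and $\Lambda_{L+2}\subseteq\Gamma$, then $\x$ reads $\ell$ outside $\Gamma$.
\item[(c)] If $\x$ and $\x'$ clash and both read $\ell$ outside $\Gamma$, then $I_\ell(\x,\Gamma)=I_\ell(\x',\Gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), $\ell$ has greater rank than every lane outside $\Gamma_0$, as the chain is decreasing.
In (b), every lane outside $\Gamma$ has rank zero, and ties go to the mode.
In (c), $F(\x)$ and $F(\x')$ agree at the entries of $\ell$ that are not hidden, so $\x$ and $\x'$ agree there as well.
\end{proof}

In the rest of this section, we suppose that $\x$ and $\x'$ clash, and we mark with a prime all objects that Algorithm~\ref{algo:map} defines for $\x'$.
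By Lemma~\ref{lem:read}(a) and (c),
\begin{equation}
\label{eq:common}
	I_\ell(\x,\Gamma)=I_\ell(\x',\Gamma)\qquad\text{if $\Gamma$ is a member of both chains and }\ell\in\Gamma\enspace.
\end{equation}
We say that $\x$ and $\x'$ \emph{agree before stage $s$} if every level $h\in[L]$ with $h<s$ succeeds for both or fails for both, and, in the case $s=L+2$, also $b=b'$.
Then $\R_s=\R'_s$ and $u_g=u'_g$ for all $g\le\min\{s,L\}$, and if $s>L$, then $f=f'$.

\begin{lemma}
\label{lem:same-core}
If $\x$ and $\x'$ agree before stage $s$, then $\Lambda_s=\Lambda'_s$.
\end{lemma}
\begin{proof}
By symmetry, it suffices to show that $\Lambda_s\subseteq\Lambda'_s$.
We first show that $\Lambda_s$ lies in the first member $\Lambda'_{L+2}$ of the chain of $\x'$, and then that it survives in this chain down to $\Lambda'_s$.

\subparagraph*{Entering the chain.}
Let $\Gamma\coloneqq\Lambda_s\cup\Lambda'_{L+2}$, which is small, as it is a union of two cores.
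By Lemma~\ref{lem:core}(b), it suffices to prove that $\Gamma\subseteq\Phi'_{L+2}(\Gamma)$.
By Lemma~\ref{lem:core}(a), we have $\Lambda'_{L+2}\subseteq\Phi'_{L+2}(\Gamma)$.
Since $\Lambda_s=\Phi_s(\Lambda_s)$, it remains to consider a rule of $\R_s$ that fires at $(\x,\Lambda_s)$ and claims a set $C\subseteq\Lambda_s$, and to show that $C\subseteq\Phi'_{L+2}(\Gamma)$.

Suppose first that it is a wake-up rule.
Then $s=L+2$ and $b=b'$, and the rule belongs to $\R'_{L+2}$.
By Lemma~\ref{lem:read}(b) and (c), we have $I^b(\x,\Gamma)=I^b(\x',\Gamma)$.
The rule fires at $(\x,\Gamma)$ by Lemma~\ref{lem:core}(a), so it fires at $(\x',\Gamma)$, where it claims the same set $C$.

Now suppose that it is a full rule $\full(u_g,\theta_g,B)$.
Then $u_g=u'_g$.
The vertex $\x$ reads every lane of $\Lambda_s$ outside $\Gamma$, by Lemma~\ref{lem:read}(a).
The vertex $\x'$ reads every lane of $\Lambda'_{L+2}$ and every lane of type $b'$ outside $\Gamma$, by Lemma~\ref{lem:read}(a) and (b).
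So~\eqref{eq:nested} and Lemma~\ref{lem:read}(c) give
\begin{equation}
\label{eq:shared}
	I_\ell(\x,\Lambda_s)\subseteq I_\ell(\x,\Gamma)=I_\ell(\x',\Gamma)\quad\text{for all $\ell\in C$ that have type $b'$ or lie in }\Lambda'_{L+2}\enspace.
\end{equation}
We claim that
\begin{enumerate}
\item[(i)] some full rule of $\R'_{L+2}$ with the string $u_g$ fires at $(\x',\Gamma)$, and
\item[(ii)] the sample lanes of $u_g$ of type $1-b'$ lie in $\Lambda'_{L+2}$.
\end{enumerate}

If $g>f'$, then level $g$ succeeds for $\x'$, so $\full(u_g,\theta_g,\{0,1\})$ fires at $(\x',\Lambda'_g)$.
If $g=f'$, then $\R'_{L+2}$ contains $\full(u_g,\theta_g,\varnothing)$, which always fires.
In both cases, by Lemma~\ref{lem:core}(a), a full rule of $\R'_{L+2}$ with the string $u_g$ fires at $(\x',\Lambda'_{L+2})$ and at $(\x',\Gamma)$.
This gives (i), and it gives (ii) because $\Phi'_{L+2}(\Lambda'_{L+2})=\Lambda'_{L+2}$.

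If $g<f'$, then $b'\in B$.
Indeed, $B=\varnothing$ occurs only if $s>L$ and $g=f=f'$, and $B=\{b\}$ occurs only if $s=L+2$, where $b=b'$.
So $u_g$ passes $I^{b'}(\x,\Lambda_s)$ at threshold $\theta_g$.
By~\eqref{eq:shared} and Lemma~\ref{lem:local}(b), it passes $I^{b'}(\x',\Gamma)$.
Thus the rule $\full(u_g,\theta_g,\{b'\})\in\R'_{L+2}$ fires at $(\x',\Gamma)$, which is (i).
By~\eqref{eq:widened} and Lemma~\ref{lem:local}(b), $u_g$ also passes $\tilde I^{b'}(\x',\Lambda'_{L+2})$.
Thus the rule $\wake(u_g,\theta_g,b')\in\R'_{L+2}$ fires at $(\x',\Lambda'_{L+2})$, which gives (ii).

By (ii), the inclusion~\eqref{eq:shared} holds for all sample lanes of $u_g$ of both types.
By Lemma~\ref{lem:local}(a), the rule in (i) therefore claims a superset of $C$ at $(\x',\Gamma)$.
So $C\subseteq\Phi'_{L+2}(\Gamma)$ in all cases, and we conclude that $\Lambda_s\subseteq\Lambda'_{L+2}$.

\subparagraph*{Surviving in the chain.}
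If $s=L+2$, we are done.
Otherwise, $\R_s=\R'_s$ consists of full rules.
Every step of the chain of $\x'$ on the way from $\Lambda'_{L+2}$ to $\Lambda'_s$ replaces a member $\Gamma$ by $\Phi'_r(\Gamma)$, for some $r\ge s$.
Suppose that $\Lambda_s\subseteq\Gamma$.
By Lemma~\ref{lem:read}(a), both vertices read every $\ell\in\Lambda_s$ outside $\Gamma$, so $I_\ell(\x,\Lambda_s)\subseteq I_\ell(\x,\Gamma)=I_\ell(\x',\Gamma)$.
Applying Lemma~\ref{lem:transfer} to the rules of $\R_s$ that fire at $(\x,\Lambda_s)$ gives
\[
	\Lambda_s=\Phi_s(\Lambda_s)\subseteq\Phi'_s(\Gamma)\subseteq\Phi'_r(\Gamma)\enspace.
\]
By induction along the chain, $\Lambda_s\subseteq\Lambda'_s$.
\end{proof}

\begin{lemma}
\label{lem:uso}
The map $F$ is a USO.
\end{lemma}
\begin{proof}
Suppose that $\x$ and $\x'$ clash.
We show by induction that they agree before every stage, which is trivial for stage~$1$.
Suppose that they agree before stage $h\le L$, so that $\Lambda_h=\Lambda'_h$ by Lemma~\ref{lem:same-core}.
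If level $h$ succeeds for $\x$, then its rule fires at $(\x,\Lambda_h)$ and claims a subset of $\Lambda_h$.
By~\eqref{eq:common} and Lemma~\ref{lem:transfer}, it also fires at $(\x',\Lambda'_h)$.
The converse is symmetric, so the vertices agree before stage $h+1$.
For stage $L+1$, we get $f=f'$ and $\Lambda_{L+1}=\Lambda'_{L+1}$.
By~\eqref{eq:common}, the two vertices have the same heavy bands, so $b=b'$.
Hence they agree before stage $L+2$, and $\Lambda_{L+2}=\Lambda'_{L+2}$.

So the two chains start with the same set, and $\R_s=\R'_s$ for all $s$.
Suppose that both runs of the second loop have reached the same set $\Gamma$ in round $s$.
The rules of $\R_s$ are full rules, and $\Phi_s(\Gamma)$ and $\Phi'_s(\Gamma)$ are subsets of $\Gamma$.
By~\eqref{eq:common} and Lemma~\ref{lem:transfer}, each of these two sets contains the other.
By induction, the two chains are equal.

The chain and the mode determine the output, so $F(\x)=F(\x')$.
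By the definition of a clash, $\x$ and $\x'$ then agree at every entry, although they are distinct.
So no two vertices clash, and Proposition~\ref{prop:sw} applies.
\end{proof}

\section{Evaluating the orientation}
\label{sec:evaluation}

Line~\ref{line:key} of Algorithm~\ref{algo:map} asks for strings that may be out of reach with line access.
The next lemma shows that we can do without them.

\begin{lemma}
\label{lem:silent}
Let $g\in[L]$ with $u_g\notin\mathcal{L}(\x)$, and let $\Lambda$ be small.
Then $\full(u_g,\theta_g,\{0,1\})$ does not fire at $(\x,\Lambda)$.
If $g<f$, then neither $\full(u_g,\theta_g,\{b\})$ nor $\wake(u_g,\theta_g,b)$ fires at $(\x,\Lambda)$.
\end{lemma}
\begin{proof}
The average error of the rows and the average error of the columns add up to one.
So some band has error at least $1/2=(11L+11)\eta>\theta_g+10\eta$.
Lemma~\ref{lem:decode}, applied to the type of this band, gives the first claim.
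If $g<f$, then by Lemma~\ref{lem:heavy} and~\eqref{eq:nested}, some band of type $b$ has error greater than $\theta_f-\eta\ge\theta_g+10\eta$.
So Lemma~\ref{lem:decode} gives the second claim.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:embed}]
By Lemma~\ref{lem:uso}, the map $F_\w$ of Algorithm~\ref{algo:map} is a USO of dimension $N=\Oh(L^{96})$.
On input $\x$, the algorithm $\A$ computes $\mathcal{L}(\x)$ and follows Algorithm~\ref{algo:map} with two changes.

First, in line~\ref{line:key}, it checks the pairs $(t+2^{L-h},w)$ for all $w\in\mathcal{L}(\x)$.
This finds $u_h$ if and only if $u_h\in\mathcal{L}(\x)$.
If $u_h$ is not found, then $\A$ lets level $h$ fail and omits the rule $\full(u_h,\theta_h,\{0,1\})$, and it later omits the two rules of line~\ref{line:top} with $g=h$.

Second, if $f\ge1$, then it obtains the key $u_f=w_{t+1}$ for line~\ref{line:next} (Lemma~\ref{lem:heavy}) by one step from $(t,w_t)$.
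This pair is known, since it is $(0,w_0)$ or it was found at the last successful level.

By Lemma~\ref{lem:silent}, the omitted rules fire at no small set.
So, by induction over the stages, the operators used by $\A$ agree with the operators $\Phi_s$ on all small sets.
They therefore have the same cores, and $\A$ obtains the same outcomes of the levels, the same mode and the same chain as Algorithm~\ref{algo:map}.
Thus it outputs $F_\w(\x)$.

Every core is computed as in the proof of Lemma~\ref{lem:core}, with at most $2m+1$ applications of an operator, and the chain has at most $2m+1$ members.
One application evaluates $\Oh(L)$ tests, which compare averages of rational numbers with $\Oh(\log(L+1))$ bits.
Together with Lemmas~\ref{lem:envelope} and~\ref{lem:decode}, this bounds the run time by $\poly(L)$.

Finally, let $\x$ be the sink, so that $F_\w(\x)=\x$.
By Lemma~\ref{lem:read}(a), $\x$ reads every $\ell\in\Lambda_{L+1}$ outside $\Lambda_{L+1}$, so the lower endpoint of $I_\ell(\x,\Lambda_{L+1})$ is zero.
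If $f\ge1$, then $\theta_f-\eta>0$, so no band is heavy, contrary to Lemma~\ref{lem:heavy}.
Hence every level succeeds.
Then $u_L=w_T$, and $\A$ has found the pair $(T,w_T)$ at level $L$.
\end{proof}

\section{Finishing the proof}
\label{sec:proof}

A verifiable line may have several valid strings at one time, so it need not define a sequence.
This does no harm, because $\A$ looks at only a few pairs.

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Membership is Proposition~\ref{prop:member}.
For hardness, let $p$ be a polynomial that bounds the run time of $\A$, and let $L_0$ be a constant such that $2p(L)<2^L$ for all $L\ge L_0$.
Given an instance of \ueopl{}, we apply Lemma~\ref{lem:line} with $L\coloneqq\max\{n,n',L_0\}$.
We then build a circuit $F$ that, on input $\x$, simulates $\A$ for time $p(L)$.
It answers a check of $(t,w)$ with yes if this pair is valid, and a step from a known pair $(t,w)$ with $(t+1,\nxt(t,w))$.
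If $\A$ attempts a step from a pair that is not known, or does not return a vertex in time, then the circuit outputs $\mathbf{0}$.
This circuit can be built in polynomial time.
By Definition~\ref{def:line}, every pair that becomes known in a simulation is valid.

Consider a solution of \uso{} for $F$, that is, a fixed point or two clashing vertices.
We run the simulation on these one or two vertices, and we collect all pairs that become known.
If two of them have the same time and different strings, then they are a solution of the verifiable line.

Otherwise, we define a sequence $\w$, which is needed only for the analysis.
If a pair $(t,w)$ has been collected, then let $w_t\coloneqq w$.
For every other time $t$, let $w_t$ be a string that occurs in no check of these simulations, which exists as $2p(L)<2^L$.
All answers in the simulations are correct for $\w$.
This is clear for steps and for checks with answer yes.
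If a check of $(t,w)$ has answer no, then $w\ne w_t$, because either $(t,w_t)$ is valid or $w_t$ was never checked.
So the simulations are runs of $\A$ with line access to $\w$, and $F$ agrees with $F_\w$ on the given vertices.
Since $F_\w$ is a USO, the solution is not a clash.
So it is the sink of $F_\w$, and by Theorem~\ref{thm:embed}, we have collected a valid pair with time $T$.

In both cases, we find a solution of the verifiable line in polynomial time, and Lemma~\ref{lem:line} turns it into a solution of the given instance.
If the instance has no violations, then the valid pairs form a sequence $\w$, and $F=F_\w$ is a USO.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:query}]
For a large dimension $N$, choose $L=\Omega(N^{1/96})$ such that the dimension in Theorem~\ref{thm:embed} is at most $N$.
We extend $F_\w$ to dimension $N$ by the constant value zero in the additional entries.
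This creates no clash, since clashing vertices would agree in the additional entries and clash in the original ones.

Choose $w_0,\ldots,w_T$ independently and uniformly at random.
Suppose that an algorithm finds the sink with probability at least $1/2$ after at most $R$ evaluations.
We answer its evaluations with $\A$, and we run $\A$ once more on its output.
This makes at most $R'\coloneqq(R+1)\cdot p(L)$ checks and steps, where $p$ bounds the run time of $\A$, and $(T,w_T)$ becomes known with probability at least $1/2$.

Suppose that $R'\le2^L/4$.
Given all previous answers, every string $w_t$ that is not yet known is uniformly distributed over the at least $2^L-R'$ strings that have not been rejected for time $t$.
So the probability that some check finds a string that was not known before is at most $R'/(2^L-R')\le1/3$.
Without such a check, $(T,w_T)$ becomes known only after $T>R'$ steps.
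This is a contradiction, so $R'>2^L/4$, and $R=2^{\Omega(L)}=2^{\Omega(N^{1/96})}$.
\end{proof}

\end{document}
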